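# First-Order Theories of Mapping Class, Right-Angled Artin and Hyperbolic Groups: Convexity and Decidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the elementary theory is decidable for every mapping class group of an orientable surface of finite type (in particular for every braid group), for every right-angled Artin group, and for every hyperbolic group, with or without torsion. In place of the Diophantine envelope of a definable set we use convex subgroups of a nonstandard model, that is, subgroups with a connected orbit in an asymptotic cone. They allow us to show that each of these groups is an elementary subgroup of its interpretation in every model of a suitable recursive theory of arithmetic.

&nbsp;

In a long series of papers Sela described the definable sets over free and torsion-free hyperbolic groups. He reduced formulas to Boolean combinations of ∀∃ formulas [Se1], [Se2], proved stability [Se3], and analyzed definable equivalence relations [Se4]. The central object of [Se4] is the Diophantine envelope of a definable set: finitely many towers that cover the set and have generic points in it. Envelopes are built by the sieve procedure, which rests on Makanin–Razborov diagrams and a delicate termination argument. Sela expresses there the hope that such methods will reach other groups.

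The most basic question about the theory of a group, asked by Tarski for free groups, is whether it is decidable. Makanin decided the universal and positive theories of free groups [Ma]. Kharlampovich and Myasnikov gave algorithms for the full theory of free groups [KM1] and of torsion-free hyperbolic groups [KM2]. Beyond these groups the published results that we know concern fragments. The existential theory is decidable for hyperbolic groups with torsion [DG]. The existential and positive theories are decidable for right-angled Artin groups [DM], [DL]. André and Fruchter analyzed ∀∃ sentences over acylindrically hyperbolic groups [AF].

Our goal is to prove that the full first-order theory, with constants for all group elements, is decidable for each of the following groups:

1. every hyperbolic group, torsion allowed (theorem 6.1);
2. every right-angled Artin group (theorem 6.2);
3. every finite index subgroup of the mapping class group of a compact orientable surface with finitely many punctures, and in particular every braid group and pure braid group (theorem 6.3).

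Consequently none of these groups interprets the ring of integers. The proof uses neither the sieve nor quantifier elimination, and for free groups it is independent of [KM1].

The main tool is the notion of a *convex subgroup*. Suppose that a group acts on a hyperbolic space, and interpret it in a nonstandard model of arithmetic. For an infinite integer $s$, the elements of length $O(s)$ act transitively on a real tree, and those of length $o(s)$ form a point stabilizer. A subgroup between the two is convex if its orbit is connected. We show, by induction on formulas, that convex subgroups are elementary.

The inductive hypothesis says that every abstract isomorphism between convex subgroups preserves a given formula. This gives enough freedom to shrink a witness until it lies in a prescribed convex subgroup. As with envelopes, a definable set is reached through generic points of free, abelian and surface pieces. No termination argument is needed, since a shortest witness forces us to look at only one scale.

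Several ingredients are borrowed. Replacing variables by generic words goes back to Merzlyakov [Me], and shrinking surface pieces is the shortening argument of Rips and Sela [RS]. We use the structure theory of real trees as it appears in [GLP], [Gu] and [Ho]. The normal form in lemma 5.1 is modeled on [CLM]. Groups interpreted in nonstandard arithmetic are studied, for other purposes, in [MN].

The paper is organized as follows. In the first section we define hierarchies, the common structure of our three classes, and reduce decidability to a statement on nonstandard models. The second section introduces convex subgroups, and the third constructs the basic pieces and shows that they can be shrunk. The fourth section proves the main technical result, theorem 4.3. In the fifth we apply it to the levels of a hierarchy one at a time. The last section constructs the hierarchies.

Our algorithms search for proofs, and we obtain no bound on their running time. We do not prove stability or elimination of imaginaries for the new classes.

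## §1. Hierarchies and their Nonstandard Models

In the next definition, $Z$ accounts for the boundary twists of a subsurface. On a first reading one may take $Z=1$ and $H=\Gamma$.

**Definition 1.1.** A *controlled action* is a cobounded action of a group $\Gamma$ on a connected hyperbolic graph $X$ with base vertex $x_0$, together with normal subgroups $Z\le H$ of $\Gamma$, such that:

1. $H$ has finite index in $\Gamma$. The group $Z$ is finitely generated, central in $H$, and acts trivially on $X$.
2. $\Gamma/Z$ acts acylindrically.
3. For every $r$ there are a constant $c$ and a finite set $\mathcal F$ of finite subgroups of $\Gamma/Z$ with the following property. Every finite subgroup that moves a vertex $x$ by at most $r$ equals $gFg^{-1}$, with $F\in\mathcal F$ and $d(x,gx_0)\le c$.

We take the members of $\mathcal F$ pairwise non-conjugate, and write $|g|=d(x_0,gx_0)$.

**Definition 1.2.** Let $G$ be generated by a finite symmetric set $S\ni1$. A *hierarchy* on $G$ is a sequence of subgroups $H_1,\dots,H_m=G$, with the following data for each $H=H_i$:

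- a controlled action $(\Gamma,H,Z,X)$;
- a subgroup $N\le G$ in which $H$ is normal, and an action of $N$ on $X$ extending that of $H$;
- an $N$-equivariant map $\pi:G\to X$ with $\pi(1)=x_0$;
- a symmetric $G$-invariant relation $\perp$ on $G/N$.

For some constant $c$ we require:

- **(H1)** Each $n\in N$ acts on $H$ by conjugation as does some $\gamma\in\Gamma$ with $|\gamma|\le|n|+c$.
- **(H2)** If $gN\perp N$, then $gHg^{-1}$ lies in $N$ and commutes with $H$.
- **(H3)** If $g\notin N$, then $\pi(gH)$ has diameter at most $c$. So does $\pi(gN)$, unless $gN\perp N$.
- **(H4)** For all $g\in G$ and $j<i$, the sets $\pi(gS)$ and $\pi(gH_j)$ have diameter at most $c$.
- **(H5)** For each $r$, the elements of $H$ of length at most $r$ are products of boundedly many elements of $S\cup H_1\cup\dots\cup H_{i-1}$.

The hierarchy is *arithmetical* if $G$ has solvable word problem and all these data are definable in $(\mathbb N,+,\cdot)$.

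We need some standard facts on acylindrical actions. For a loxodromic $u\in\Gamma$, let $E(u)$ be the stabilizer of its pair of fixed points at infinity. Let $E^+(u)$ be the subgroup that fixes both points.

**Proposition 1.3** (see [Bo], [DGO, §6], [Os]). *For a controlled action there are constants $r_0$ and $c$ such that:*

1. *A finite subgroup of $\Gamma/Z$ that moves a vertex $x$ by at most $r$ moves some vertex within $r+r_0$ of $x$ by at most $r_0$.*
2. *A non-loxodromic element that moves the ends of a geodesic by at most $r$ moves by at most $r_0$ each point of it at distance at least $r+r_0$ from the ends. At most $c$ elements of $\Gamma/Z$ move two given vertices, at distance at least $c$ from each other, by at most $r_0$.*
3. *A loxodromic $u$ has a quasi-axis, with uniform constants, that passes within $c(1+d(x,ux))$ of every vertex $x$. The group $E(u)$ has a normal subgroup $\langle v\rangle\times Z$ of index at most $c$, where $v\in H$ translates by at most $c(1+d(x,ux))$.*
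4. *If the quasi-axes of $u$ and $u'$ stay $r$-close for length at least $c(1+r+d(x,ux)+d(x',u'x'))$, for some vertices $x,x'$, then $E(u)=E(u')$. If $E(u)\ne E(u')$, then $E(u)\cap E(u')$ is finite over $Z$.*
5. *A subgroup of $\Gamma/Z$ has bounded orbits, or is virtually cyclic and contains a loxodromic, or contains loxodromics $u,u'$ with $E(u)\neq E(u')$.*

**Lemma 1.4.** *Let $K\le\Gamma$ be the preimage of a finite subgroup of $\Gamma/Z$, and let $C$ be its centralizer in $H$.*

1. *There is $M\le Z$, normal in the normalizer of $K$, such that $M\cap C=1$ and $CM$ has finite index in that normalizer.*
2. *Suppose that $C$ has unbounded orbits and is not virtually cyclic modulo $Z$. Then there are loxodromics $a_1,\dots,a_k\in C$, $k\ge2$, with distinct groups $E(a_j)$, such that $a_j$ is central in $E^+(a_j)/Z$, and $K'=\bigcap E^+(a_j)$ is finite over $Z$ and normalized by $C$.*

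*Proof:* (1) The elements of the normalizer that lie in $H$ and act trivially on $K/Z$ form a subgroup of finite index. It maps, with kernel $C$, to the group of crossed homomorphisms $K/Z\to Z$. The image of $Z$ is the group of coboundaries, and $H^1(K/Z,Z)$ is finite. Hence $CZ$ has finite index. The normalizer acts on $Z$ through a finite group. So Maschke's theorem gives a torsion-free invariant $M$ that complements $C\cap Z$ up to finite index.

(2) Let $K'$ be the intersection of the groups $E^+(a)$ over all loxodromic $a\in C$. It is finite over $Z$ and is attained by finitely many $a$. Replace these by suitable powers. ∎

Fix an arithmetical hierarchy on $G$. Let $\mathsf T$ be Peano arithmetic together with finitely many true sentences, which state the following for each level:

- definition 1.1, using only the instance $r=r_0$ in (2) and (3);
- definition 1.2, using in (H5) a single $r$, larger than twice the coboundedness constant of $H$ plus one;
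- parts (1)–(4) of proposition 1.3;
- for the members of $\mathcal F$, lemma 1.4 and the alternative of proposition 1.3(5) that holds for $C$.

All constants, coset representatives and elements $a_j$ in these sentences are named by numerals. The theory $\mathsf T$ is recursive and true in $\mathbb N$.

Let $\mathcal N$ be a $(2^{\aleph_0})^+$-saturated model of $\mathsf T$. A star denotes interpretation in $\mathcal N$, and *internal* means definable in $\mathcal N$ with parameters. Every nonempty internal set of numbers has a least element. The multiplication of $G$ is computable, hence represented in Peano arithmetic, so $G$ is a subgroup of $G^*$.

**Proposition 1.5.** *If $G\prec G^*$ for every such $\mathcal N$, then the theory of $G$ with constants is decidable.*

*Proof:* Every model of $\mathsf T$ has a saturated elementary extension. By the completeness theorem, a sentence holds in $G$ if and only if $\mathsf T$ proves its arithmetical translation. So we search in parallel for a proof of the translation and for a proof of its negation. ∎

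## §2. Cones and Convex Subgroups

In sections 2–4 we fix one controlled action. A *scale* is an infinite $s\in\mathcal N$. Let $\mathcal W$ be the group of $g\in\Gamma^*$ with $|g|/s$ finite, and $\mathcal O$ the group of those with $|g|/s$ infinitesimal. Put $\mathcal H=H^*\cap\mathcal W$, and let $\|g\|$ be the standard part of $|g|/s$.

The norm $\|\cdot\|$ makes $T=\mathcal W/\mathcal O$ a real tree, the asymptotic cone of $X$, with base point $o$. The group $\mathcal H$ acts transitively on $T$, and $Z^*$ acts trivially.

For a nondegenerate segment $I$, let $K(I)$ be its pointwise stabilizer in $\mathcal W$. We call $I$ *periodic* if $K(I)$ contains an element that is loxodromic in the sense of $\mathcal N$. For a subgroup $K$, let $C(K)$ be its centralizer in $\mathcal H$.

**Lemma 2.1.**

1. *If $I$ is not periodic, then $[K(I):Z^*]\le c$, so $K(I)$ is internal. For some $\theta>0$, every element that moves both ends of $I$ by at most $\theta$ lies in $K(I)$.*
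2. *A periodic segment lies in a* periodic line *$L$, all of whose nondegenerate segments are periodic. Distinct periodic lines share at most one point. If $o\in L$, the stabilizer of $L$ is $P=R\rtimes P_o$, where $R\le\mathcal H$ is a $\mathbb Q$-vector space that acts on $L$ simply transitively by translations.*
3. *Let $I=[o,p]$ be non-periodic and $K=K(I)$. Then $K$ is conjugate by an element of $\mathcal O$ to the interpretation of the preimage of a member of $\mathcal F$, to which lemma 1.4(2) applies. The group $C(K)$ is transitive on the fixed tree of $K$.*

*Proof:* (1) The index bound is proposition 1.3(2). If no $\theta$ worked, saturation would give an element that fixes $I$ and lies outside the internal set $K(I)$.

(2) Let a loxodromic $u$ fix $I$, and let $L$ be the cone of its quasi-axis. By proposition 1.3(3), $L$ contains $I$ and is fixed pointwise by $u$ and $v$. By 1.3(4), two such lines that share a segment come from the same group $E(u)$ and coincide. In particular $P\le E(u)$.

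Let $V$ be the group of elements of $\mathcal W\cap(\langle v\rangle^*\times Z^*)$ that are divisible in $\langle v\rangle^*\times Z^*$ by every standard integer. It is a $\mathbb Q$-vector space on which $P$ acts through a finite group. By saturation, translation length is a surjection $V\to\mathbb R$. Take for $R$ an invariant complement of its kernel.

(3) By proposition 1.3(1) and definition 1.1(3), each fixed point of $K$ has the form $go$, where $g^{-1}Kg$ comes from a member of $\mathcal F$. That member is the same for all fixed points. So the normalizer of $K$ is transitive on the fixed tree, and by lemma 1.4(1) so is $C(K)$. If the centralizer had bounded orbits, this tree would be a point. If it were virtually cyclic modulo $Z$, the tree would be a periodic line. ∎

**Definition 2.2.** A subgroup $\mathcal O\le A\le\mathcal W$ is *convex* if $Ao$ is a subtree. An isomorphism $\alpha$ between convex subgroups is *admissible* if it is the identity on $\mathcal O$ and $\alpha(g)\in g\mathcal H$ for all $g$. It need not respect lengths.

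Distinct translates of $Ao$ are disjoint, because $\mathcal O\le A$. An *$A$-segment* is a segment contained in one of them.

A *frame* at $x\in T$ is an element $f_x\in\mathcal W$ with $f_xo=x$. Given frames, put $f_{xy}=f_x^{-1}f_y$. Then $[x,y]$ is an $A$-segment exactly when $f_{xy}\in A$. An equality
$$f_{xy}=u\,f_{x'y'}\,u'\qquad(u,u'\in\mathcal O)\tag{$*$}$$
says that $f_xuf_{x'}^{-1}$ carries $[x',y']$ onto $[x,y]$. We call it an *overlap*.

For a family $\mathcal S$ of segments or subtrees, let $\langle\!\langle\mathcal S\rangle\!\rangle$ be generated by $\mathcal O$ and all $f_{xy}$ with $x,y$ in a common member of $\mathcal S$. This is a convex subgroup. Its segments are the finite concatenations of translates of subsegments of members of $\mathcal S$.

**Lemma 2.3.** *The group $\langle\!\langle\mathcal S\rangle\!\rangle$ is presented over $\mathcal O$ by the generators $f_{xy}$, the relations $f_{xy}f_{yz}=f_{xz}$, and the overlaps among the generators. In particular:*

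1. *If $A$ and $B$ are convex and $A\cap B=\mathcal O$, then $\langle A,B\rangle=A*_{\mathcal O}B$ is convex.*
2. *Let $Y\ni o$ be a subtree, with stabilizer $P$, that meets each of its other translates in at most one point. Choose frames $f_x$ at representatives of the $P$-orbits in $Y$, with $f_o=1$. Then $\langle\!\langle Y\rangle\!\rangle$ is generated by $\mathcal O$, $P$ and these frames. The only further relations identify $f_x^{-1}pf_x$, for $p\in P_x$, with the corresponding element of $\mathcal O$.*

*Proof:* A word in the generators traces a concatenation of segments in $T$. If it backtracks at a junction, an overlap cancels the maximal common part. This either removes the backtracking there or reduces the number of segments. By induction, the word is equivalent to an element of $\mathcal O$ or to a word that traces a nondegenerate geodesic. The latter is nontrivial.

In (1) there are no nondegenerate overlaps between $A$-segments and $B$-segments. In (2) every nondegenerate overlap is induced by an element of $P$. ∎

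## §3. Three Basic Pieces

**Definition 3.1.** A convex subgroup $Q$ is *contractible* if, for every finite $F\subset Q$ and $\varepsilon>0$, some admissible automorphism $\sigma$ of $Q$ satisfies $\|\sigma(f)\|<\varepsilon$ for all $f\in F$.

**Proposition 3.2.** *If $L$ is a periodic line, then $\langle\!\langle L\rangle\!\rangle$ is contractible.*

*Proof:* Translate $L$ so that it contains $o$. By lemmas 2.1(2) and 2.3(2), $\langle\!\langle L\rangle\!\rangle=\mathcal O*_{P_o}(R\rtimes P_o)$. Divide the vector space $R$ by a large integer. ∎

An action on a real tree $Y$ is of *surface type* if it is dual to an arational measured foliation on a compact hyperbolic 2-orbifold $\Omega$ whose singularities are cone points. Its nontrivial point stabilizers are the conjugates of the boundary and cone groups. The group has no free splitting relative to them.

Such an action has dense orbits and is *indecomposable* [Gu]. This means that, for nondegenerate segments $I,J\subset Y$, the segment $J$ is covered by finitely many translates of $I$, consecutive ones having nondegenerate intersection.

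**Theorem 3.3** (Rips, Sela; [Gu, theorem 5.1]). *Let a finitely generated group act nontrivially and minimally on a real tree, with trivial arc stabilizers. Suppose that it has no free splitting relative to the point stabilizers. Then there is a nondegenerate subtree that meets each of its other translates in at most one point, and whose stabilizer acts on it either with surface type or as a group with dense orbits on a line.*

In [Gu] the splittings are relative to finitely many elliptic subgroups, which suffices by Grushko's theorem. A simplicial piece would give a free splitting, and there are no mirrors because arc stabilizers are trivial.

We call $P\le\mathcal W$ a *surface subgroup*, with tree $Y\subset T$ and kernel $K\le P$, if every nondegenerate segment of $Y$ is non-periodic with stabilizer $K$, and $P/K$ acts on $Y$ with surface type. The segments of such trees are *surface segments*.

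**Lemma 3.4.** *Every surface subgroup lies in one whose tree $Y$ has the property that $gY\cap Y$ is nondegenerate only for $g$ in that subgroup.*

*Proof:* Let $P,Y,K$ be as above, and suppose that $gY\cap Y$ contains a nondegenerate segment $J$. Then $g$ normalizes $K$. Put $P_1=\langle P,g\rangle$ and $Y_1=P_1Y$, and work modulo $K$. The action of $P_1$ on $Y_1$ is minimal and has trivial arc stabilizers.

Suppose that $P_1$ splits freely relative to the point stabilizers. Then $P$ and $P'=gPg^{-1}$ each fix a unique vertex of the Bass–Serre tree. The two vertices differ, as otherwise $P_1$ would fix them. Hence $\langle P,P'\rangle=P*P'$.

Apply indecomposability to three disjoint subsegments of $J$. We get a finite subset of $P\setminus\{1\}$ such that each $x\in J$ is sent into $J$ by at least two of its elements, and likewise for $P'$. So at least $2^n$ alternating words of length $n$ in these elements keep $x$ in $J$ at every step.

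For all but countably many $x$, each of these words acts near $x$ as a product of $n$ isometries of $\mathbb R$ taken from a fixed finite set. The number of such products is polynomial in $n$. So two different words agree on a segment, a contradiction.

Theorem 3.3 therefore gives a subtree $Y'$ of $Y_1$, which we may assume shares a segment with $Y$. By indecomposability $Y\subset Y'$. Then $P$ and $g$ stabilize $Y'$, so $Y'=Y_1$. As $Y$ is not a line, $P_1$ is a surface subgroup.

The index $[P_1:P]$ is finite. Otherwise the compact core of the corresponding cover of the orbifold would have a boundary component in the interior of the cover. An essential arc with ends on that component would split $P$ freely relative to its point stabilizers.

The Euler characteristics of our orbifolds are at most $-1/42$, so the index is bounded in terms of $P$. After finitely many such enlargements we reach the required subgroup. ∎

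**Proposition 3.5.** *If $Y$ is as in lemma 3.4, then $\langle\!\langle Y\rangle\!\rangle$ is contractible.*

*Proof:* Let $P$ be the surface subgroup and $K$ its kernel. Translate $Y$ so that $o\in Y$ and $P_o=K$. Remove from $\Omega$ discs around the cone points, and around one regular point, which we regard as a cone point of order 1. Let $\Pi$ be the free fundamental group of what remains. Let $\mathrm{Mod}$ be its mapping class group, relative to the boundary and the base point.

The shortening argument ([RS, §5]; see [RW] for orbifolds) gives $\sigma_n\in\mathrm{Mod}$ such that $d(o,\sigma_n(p)o)\to0$ for every $p\in\Pi$. Indeed, first returns to a short transversal give short generators, and these come in finitely many topological types. The $\sigma_n$ can be taken in any given subgroup of finite index: pass to a subsequence in one coset, and compose with a fixed element.

*Lifting to $P$.* Put $C_P=C(K)\cap P$. By lemmas 2.1(3) and 1.4(1), there is $M\le Z^*$, normal in $P$, such that $M\cap C_P=1$ and $MC_P$ has finite index in $P$. Let $\bar P,\bar K,\bar C$ be the images of $P,K,C_P$ modulo $M$. Choose a lift $\lambda:\Pi\to\bar P$ of the map $\Pi\to P/K$.

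Then $\bar P$ is the quotient of $\bar K\rtimes_\lambda\Pi$ by one relation $b_j^{n_j}=k_j$ for each cone point. The subgroup $\Pi_0=\lambda^{-1}(\bar C)$ is normal of finite index in $\Pi$.

Consider the $\sigma\in\mathrm{Mod}$ that change every loop at the base point, and every path from it to the boundary, by an element of $\Pi_0$. They form a subgroup of finite index. Such a $\sigma$ is trivial on $\Pi/\Pi_0$, and conjugates each boundary element by an element of $\Pi_0$. So $k\mapsto k$, $\lambda(p)\mapsto\lambda(\sigma p)$ defines an automorphism of $\bar P$ that is trivial on $\bar P/\bar C$.

The group $P$ is the fiber product of $P/C_P$ and $\bar P$ over $\bar P/\bar C$. Using the identity on the first factor, we get an automorphism $\tilde\sigma$ of $P$. It is trivial on $K$ and on $P/C_P$. On each point stabilizer $P_x$ it is conjugation by some $\gamma_x\in C_P$, with $\gamma_x=1$ if $P_x=K$. By lemma 2.3(2), setting $f_x\mapsto\gamma_xf_x$ extends $\tilde\sigma$ to an admissible automorphism of $\langle\!\langle Y\rangle\!\rangle$.

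*Shrinking.* We have to make finitely many elements of $P$ and finitely many frames short. The elements of $P$ become short under $\tilde\sigma_n$. If $P_x=K$, we first choose the representative $x$ close to $o$, which only enlarges the finite subset of $P$. Otherwise take $p\in P_x\setminus K$. Then $\gamma_xx$ is the unique fixed point of $\tilde\sigma_n(p)$ in $Y$, so $\|\gamma_xf_x\|=\|\tilde\sigma_n(p)\|/2\to0$. ∎

The third piece is a segment without repetitions.

**Lemma 3.6.** *Let $K$ be the stabilizer of a non-periodic segment $[o,p]$. Let $\ell>0$, and let $\mathcal S$ be a finite family of segments. There is $w\in C(K)$ with $\|w\|=\ell$ such that $J=[o,wo]$ shares no nondegenerate segment with a translate of a member of $\mathcal S$, and $gJ\cap J$ is nondegenerate only for $g\in K$.*

*Proof:* By lemma 2.1(3) we may assume that $K$ comes from $\mathcal F$. Take $a_1,\dots,a_k$ and $K'$ from lemma 1.4(2). Since $C(K)$ normalizes $K'^*$, the group $K'^*$ fixes the orbit $C(K)o$, which contains $[o,p]$. Hence $K'^*\le K$.

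Given $\varepsilon>0$, consider a finite product $w=a_1^{m_1}a_2^{m_2}\cdots$, with the indices of the $a_j$ read modulo $k$ and with $m_j\in\mathcal N$. Choose the lengths $\|a_j^{m_j}\|$ positive, distinct, smaller than $\varepsilon/(k+4)$, and with sum $\ell$. Choose them also different from the countably many lengths of maximal periodic subsegments of members of $\mathcal S$.

By lemma 2.1(2), the factors trace a geodesic $J$ and are its maximal periodic subsegments. An intersection of length $\varepsilon$ with a translate of a segment contains $k$ consecutive factors in its interior. So it cannot come from a member of $\mathcal S$.

If it comes from $gJ$, then $g$ fixes those $k$ factors pointwise, because their lengths are distinct. Conjugate $g$ by the preceding prefix of $w$. Since $a_j$ is central in $E^+(a_j)/Z$, the conjugate lies in every $E^+(a_j)^*$, hence in $K$. So $g\in K$.

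Thus $w$ has the required properties for intersections of length at least $\varepsilon$. It therefore satisfies the internal condition that forbids the corresponding geodesics of $X^*$ to stay $\varepsilon s$-close for length $10\varepsilon s$. It also satisfies these conditions for all larger $\varepsilon$. Saturation gives one $w$ that works for all $\varepsilon$. ∎

Let $J$ be as in lemma 3.6. Choose frames $w_r\in C(K)$ at its points, for $0<r\le\ell$, with $w_\ell=w$. By lemma 2.3(2),
$$Q=\langle\!\langle J\rangle\!\rangle=\mathcal O*_K\big(K\times F(w_r:0<r\le\ell)\big).$$
We call $Q$ a *free piece*. Permutations of the basis $\{w_r\}$ are admissible, so *free pieces are contractible*. No nondegenerate subsegment of $J$ is periodic or a surface segment, since those have nontrivial self-overlaps.

Now let $[o,go]$ be non-periodic, with stabilizer $K$ and length $\ell$. By lemma 2.1(3) we can choose frames $g_r\in C(K)$ along it, and write $g=g_\ell u$ with $u\in\mathcal O$. The rule $w_r\mapsto g_r$ defines a homomorphism $\rho:Q\to\mathcal W$ that is the identity on $\mathcal O$. It does not increase $\|\cdot\|$, since it preserves the lengths of subsegments of $J$. The element $\tilde g=wu$ satisfies
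$$\rho(\tilde g)=g,\qquad\|\tilde g\|=\|g\|,\qquad\tilde gg^{-1}\in C(K).$$
We call $\tilde g$ a *free copy* of $g$. The last property implies that $ugu'=vgv'$ gives $u\tilde gu'=v\tilde gv'$, for $u,u',v,v'\in\mathcal O$.

Call a convex subgroup *full* if it is generated by finitely many segments together with all periodic segments and all surface segments. Given a full $A$, lemma 3.6 lets us choose finitely many free copies, one after another, so that
$$\hat A=\langle A,Q_1,\dots,Q_n\rangle=A*_{\mathcal O}Q_1*_{\mathcal O}\dots*_{\mathcal O}Q_n.$$
The maps $\rho$ combine to a homomorphism $\rho:\hat A\to\mathcal W$. It is the identity on $A$ and does not increase $\|\cdot\|$. We call $(\hat A,\rho)$ a *free extension* of $A$.

## §4. Invariant Relations and their Witnesses

We first show that any finite system of overlaps can be realized, with almost the same lengths, in a free extension. We use two known results.

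**Theorem 4.1.**

1. (Imanishi; [GLP, theorem 3.1]) *Consider finitely many isometries between closed subintervals of a finite union $\mathcal J$ of compact intervals, and take orbits under their restrictions to open intervals. Let $E$ be the union of those orbits of endpoints (of $\mathcal J$, of domains, and of ranges) that are finite. Then $\mathcal J\setminus E$ is a finite disjoint union of invariant open sets. Each of them is either a finite family of intervals permuted isometrically, or is* minimal: *every orbit in it is dense in it.*
2. ([Ho, theorem 5.3]) *Let $D=D_1*\dots*D_k*F_n$ be countable, with $k+n\ge2$. Let $D$ act minimally and nontrivially on a real tree $Y$, with trivial arc stabilizers and with each $D_i$ elliptic. Then there are simplicial metric $D$-trees $Y_j$, with trivial edge stabilizers and whose nontrivial vertex stabilizers are the conjugates of the $D_i$, such that translation lengths in $Y_j$ converge to those in $Y$ and there are equivariant 1-Lipschitz maps $Y_j\to Y$.*

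**Proposition 4.2.** *Let $A$ be full, and let $\mathcal J$ be a finite family of segments, regarded as disjoint, with frames at their points. Fix $\varepsilon>0$, a finite set $F$ of points of $\mathcal J$, and finitely many overlaps $(*)$ with $x,y,x',y'\in F$. There are a free extension $(\hat A,\rho)$ and elements $z_{xy}\in\hat A$, for $x,y\in F$ on a common segment, such that:*

1. *$z_{xy}z_{yt}=z_{xt}$, and the $z_{xy}$ satisfy the given overlaps;*
2. *$z_{xy}=f_{xy}$ if $[x,y]$ is an $A$-segment;*
3. *$\rho(z_{xy})=f_{xy}$, $\ z_{xy}\in f_{xy}\mathcal H$, and $\|z_{xy}\|\le d(x,y)+\varepsilon$.*

*Proof:* Add the ends of the segments to $F$. Apply theorem 4.1(1) to the isometries given by the overlaps, together with the identity maps of the intervals between consecutive points of $F$. Add to $E$ the midpoints of the intervals in the finite families, so that the system reverses none of the resulting intervals.

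An overlap is induced by some $g\in\mathcal W$. It is the product of the overlaps that $g$ induces on the subintervals cut out by $E$. So we may treat each invariant set $U$ separately, and then multiply. We may also change the frames for each $U$, since this only multiplies the $f_{xy}$ by elements of $\mathcal O$.

*Finite families.* If the intervals of $U$ are $A$-segments, put $z=f$ on them. Otherwise they are non-periodic. Replace the element $g=f_{xy}$ of one of them by a free copy $\tilde g$. Each of the others has element $ug^{\pm1}u'$, which we replace by $u\tilde g^{\pm1}u'$. This does not depend on the choice of $u$ and $u'$.

*Minimal sets that contain a nondegenerate $A$-segment.* Every point of $U$ has a neighborhood that the system carries into this segment. A germ at an end of an interval of $U$ has an infinite orbit, since otherwise nearby points would have finite orbits. So it is carried to a germ at a point of $U$. Hence the closures of the intervals of $U$ are $A$-segments, and we put $z=f$ on them.

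*Other minimal sets.* Now $U$ contains no periodic segment and no surface segment. Choose a subsegment whose stabilizer has maximal index over $Z^*$. Every point of $U$ has a neighborhood that is carried into it. So on each interval of $U$ all nondegenerate subsegments have the same stabilizer, and these stabilizers are conjugate.

By lemma 2.1(3), we can choose the frames so that all the segments $[o,f_{xy}o]$ have one stabilizer $K$. The elements $u,u'$ in the overlaps then normalize $K$. Let $D$ be generated by $K$, the finitely many relevant $f_{xy}$, these $u$ and $u'$, and an element $b\in(C(K)\cap\mathcal O)\setminus K$. For $b$ one may take a conjugate of $a_1$.

Let $Y$ be the minimal subtree of $D$. Every nondegenerate segment of $Y$ contains a translate of a nondegenerate subsegment of $U$. So $D/K$ acts on $Y$ with trivial arc stabilizers. The tree $Y$ contains no surface segment and, by lemma 2.1(1), no line on which a subgroup has dense orbits.

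Take a maximal free decomposition $D/K=D_1*\dots*D_k*F_n$ relative to the point stabilizers. By theorem 3.3 every $D_i$ is elliptic. We may assume that $D_1$ is the stabilizer of $o$.

Let $\varphi:Y_j\to Y$ be given by theorem 4.1(2), and let $v_0$ be the vertex fixed by $D_1$. Then $\varphi(v_0)=o$. For $g\in D$, the translation length of $b\cdot gbg^{-1}$ is $2d(o,go)$ in $Y$ and $2d(v_0,gv_0)$ in $Y_j$. So for large $j$, the distance $d(v_0,gv_0)$ is as close as we wish to $\|g\|$ for our finitely many $g=f_{xy}$.

For each vertex $v$ of $Y_j$ choose a frame $e_v\in C(K)$ at $\varphi(v)$, with $e_{v_0}=1$. Label the edge $(v,v')$ by $e_v^{-1}e_{v'}$, whose norm is at most the length of the edge. Labels in one orbit of edges differ by factors from $\mathcal O$ on both sides.

Replace one label in each orbit by a free copy, keeping it if it lies in $\mathcal O$. Change the other labels accordingly, as in the case of finite families. For $g\in D$, let $\psi(g)$ be the product of the new labels along $[v_0,gv_0]$, multiplied on the right by $e_{gv_0}^{-1}g\in\mathcal O$.

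Since the replacement is equivariant, $\psi:D\to\hat A$ is a homomorphism. It is the identity on $D\cap\mathcal O$. Moreover $\rho\psi(g)=g$, $\ \psi(g)\in g\mathcal H$, and $\|\psi(g)\|\le d(v_0,gv_0)$. Put $z_{xy}=\psi(f_{xy})$.

Finally, an $A$-segment with ends in $F$ is a union of intervals on which we put $z=f$. This gives (2). ∎

An internal relation $\Phi(a,h)$ between tuples from $\Gamma^*$ is *invariant* if, at every scale, it is preserved by all admissible isomorphisms between convex subgroups. If $\Phi(a,h)$ holds, we call $h$ a *witness* for $a$.

**Theorem 4.3.** *Let $\Phi$ be invariant, and suppose that $a$ has a witness. Then every convex subgroup that contains $a$ contains a witness. If the entries of $a$ have finite length, then some witness has entries of finite length.*

*Proof:* **Removing a contractible piece.** Let $B\ni a$ be convex, and let $Q$ be contractible with $B\cap Q=\mathcal O$. We claim that if $B*_{\mathcal O}Q$ contains a witness, then so does $B$.

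Write the witness as $W(q)$, where $W$ is a tuple of words with coefficients in $B$, and $q$ is a tuple from $Q$. Automorphisms of $Q$ extend by the identity on $B$. So by invariance there are tuples $q'$ of arbitrarily small norm with $\Phi(a,W(q'))$. By saturation there is such a $q'$ in $\mathcal O$, and then $W(q')$ lies in $B$.

Let $Y$ be a periodic line or a tree as in lemma 3.4. Every segment of $Y$ is covered by finitely many translates of any nondegenerate one. So $\langle\!\langle Y\rangle\!\rangle$ either lies in $B$ or meets $B$ in $\mathcal O$. Hence the claim allows us to remove periodic, surface and free pieces one at a time.

**One scale.** Suppose that $a$ and a witness $h$ lie in $\mathcal W$. We find a witness in the convex subgroup $A_0$ generated by the segments $[o,a_io]$. Let $A$ be the full subgroup generated by these segments. Any finite subset of $A$ involves finitely many pieces, so it suffices to find a witness in $A$. Suppose there is none. Then no free extension of $A$ contains one.

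Let $\mathcal J$ consist of the segments $[o,a_io]$ and $[o,h_jo]$. Entries that lie in $\mathcal O$ contribute no segment and stay unchanged below. Choose frames on $\mathcal J$, equal to $1$ at the initial points and to $a_i$ or $h_j$ at the terminal points.

Consider two nondegenerate subsegments $[x,y]$ and $[x',y']$ of the same length $\ell$, not both periodic. Let $R$ be the set of $(u,u')\in\mathcal O^2$ that satisfy $(*)$. By lemma 2.1(1), the elements $u$ that occur form finitely many cosets of $Z^*$, so $R$ is internal. By saturation there is a rational $\theta\in(0,\ell/10)$ such that every solution of $(*)$ with $|u|,|u'|\le2\theta s$ lies in $R$.

Take a variable $z_x$ for each point $x$ of $\mathcal J$, and write $z_{xy}=z_x^{-1}z_y$. Impose the following conditions.

- **(a)** $z_x=1$ at the initial points, $z_x\in f_xH^*$, and $|z_{xy}|/s$ is infinitely close to $d(x,y)$.
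- **(b)** $z_{xy}=f_{xy}$ whenever $[x,y]$ is an $A$-segment.
- **(c)** For each pair as above, the solutions of $z_{xy}=uz_{x'y'}u'$ with $|u|,|u'|\le\theta s$ are exactly the elements of $R$.
- **(d)** $\neg\Phi(a,h')$, where $h'$ is the tuple of values at the terminal points of the segments $[o,h_jo]$.

These are continuum many internal conditions. We show that they are finitely satisfiable. Given finitely many of them, apply proposition 4.2 with a small $\varepsilon$, using one overlap for each coset in each relevant $R$.

Conditions (a) and (b) hold, the lower bounds on lengths coming from $\rho$. Condition (d) holds because $h'$ lies in $\hat A$. Every element of $R$ solves the equation in (c), because $z_{xy}\equiv f_{xy}$ modulo $\mathcal H$, and $\mathcal H$ centralizes $Z^*$.

Conversely, let $z_{xy}=uz_{x'y'}u'$ with $|u|,|u'|\le\theta s$. The segments $[o,z_{xy}o]$ and $u[o,z_{x'y'}o]$ have length at least $\ell$ and $\theta$-close ends, so they meet. Hence $u,u'\in\hat A$. Applying $\rho$ gives a solution of $(*)$ with norms at most $\theta$, so $(\rho(u),\rho(u'))\in R$.

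This pair also solves the equation for $z$. Therefore $g=\rho(u)^{-1}u$ lies in $\ker\rho$ and moves both ends of $I=[o,z_{x'y'}o]$ by at most $\theta$.

Suppose that $g$ fixes no point of $I$. Then it translates the middle of $I$ by at most $\theta$, and a power of $g$ carries a point of $I$ to a point of $I$ at distance at least $\ell/2$. The 1-Lipschitz map $\hat Ao\to T$ induced by $\rho$ identifies these two points. This gives $\ell\le(\ell+\varepsilon)-\ell/2$, which is false for small $\varepsilon$.

So $g$ fixes a point of $I$, and is conjugate in $\hat A$ into $\mathcal O$. As $\rho$ is injective on $\mathcal O$, we get $g=1$. Thus $u=\rho(u)$ and $(u,u')\in R$, which proves (c).

By saturation all the conditions have a common solution. By (a), the $z_x$ are frames along geodesic segments. They satisfy exactly the same overlaps as the $f_x$: by (b) for pairs of periodic segments, and by (c) for the other pairs. By lemma 2.3, the rule $f_{xy}\mapsto z_{xy}$ defines an admissible isomorphism between convex subgroups. It fixes $a$ and sends $h$ to $h'$. So (d) contradicts invariance.

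**All scales.** Choose a witness $h$ that minimizes $s'=\max_j|h_j|$. Suppose that $s'$ is infinite and that all $|a_i|/s'$ are infinitesimal. At the scale $s'$ the tuple $a$ lies in $\mathcal O$, so the previous step gives a witness in $\mathcal O$. That witness is shorter than $h$, a contradiction.

Hence $s'$ is at most a finite multiple of $1+\max_i|a_i|$. This proves the second assertion. It also shows that $h\in\mathcal W$ at every scale at which $a\in\mathcal W$, and the previous step then gives the first assertion. ∎

## §5. Descending the Hierarchy

We return to a group $G$ with an arithmetical hierarchy. Put
$$\mathcal B_i=\langle G,H_1^*,\dots,H_i^*\rangle\le G^*,$$
so that $\mathcal B_0=G$ and $\mathcal B_m=G^*$.

Fix a level $H=H_i$. Since $H$ acts coboundedly, an element of $H^*$ of finite length is a finite product of elements of uniformly bounded length. By (H5) it lies in $\mathcal B_{i-1}$. For a convex subgroup $Q$ of $\Gamma^*$, at any scale, put
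$$Q_H=Q\cap H^*,\qquad\mathcal G(Q)=\langle\mathcal B_{i-1},Q_H\rangle.$$

**Lemma 5.1.** *If $\alpha:Q\to Q'$ is an admissible isomorphism, then its restriction to $Q_H$ extends to an isomorphism $\mathcal G(Q)\to\mathcal G(Q')$ that is the identity on $\mathcal B_{i-1}$.*

*Proof:* For $g,x,y\in G^*$, let $\delta_g(x,y)\in[0,\infty]$ be the standard part of $d(\pi(g^{-1}x),\pi(g^{-1}y))/s$. It depends only on the coset $gN^*$. Put $\mathcal G_0=\mathcal G(\mathcal O)$. By (H3), (H4) and equivariance:

- $\delta_g(x,xb)=0$ for $b\in\mathcal G_0$;
- for $q\in Q_H$, the value $\delta_g(x,xq)$ is $\|q\|$ if $xN^*=gN^*$, and is $0$ otherwise.

In particular, each $b\in\mathcal G_0\cap N^*$ has $|b|/s$ infinitesimal. By (H1) it acts on $H^*$ as an element of $\mathcal O$ does. So it normalizes $Q_H$, and its action commutes with $\alpha$.

Let $\tilde{\mathcal G}(Q)$ be the quotient of $\mathcal G_0*_{\mathcal O_H}Q_H$ by two sets of relations:

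1. those that describe the action of $\mathcal G_0\cap N^*$ on $Q_H$;
2. $[q,bq'b^{-1}]=1$, for $q,q'\in Q_H$ and $b\in\mathcal G_0$ with $bN^*\perp N^*$.

These relations hold in $\mathcal G(Q)$ and are respected by $\alpha$. So it suffices to prove that $\tilde{\mathcal G}(Q)\to\mathcal G(Q)$ is injective.

Write an element as $g_1\cdots g_nb$, where $g_k=b_kq_kb_k^{-1}$, $\ b_k,b\in\mathcal G_0$, $\ q_k\in Q_H$, and $n$ is minimal. Then no $q_k$ lies in $\mathcal O$. Put $x_k=g_1\cdots g_{k-1}b_k\in G^*$, so that $x_{k+1}\in x_kq_k\mathcal G_0$. We claim that the cosets $x_kN^*$ are distinct.

If not, take $x_lN^*=x_jN^*$ with $l<j$ and $j-l$ minimal. After dropping a prefix we may assume $l=1$. For $1<k<j$, minimality gives $\delta_{x_k}(x_1,x_j)=\|q_k\|>0$. Since $x_1$ and $x_j$ lie in one coset of $N^*$, (H3) gives $x_kN^*\perp x_1N^*=b_1N^*$.

The element $g_1$ fixes the coset $b_1N^*$. By induction on $k$, using the invariance of $\perp$ and (H2), we find that $b_kN^*\perp b_1N^*$ and that $g_k$ fixes $b_1N^*$, for all $1<k<j$. It follows that $b_jN^*=b_1N^*$. By the second set of relations we can move $g_j$ next to $g_1$, and by the first we can merge them. This contradicts the minimality of $n$.

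So if $n\ge1$, then $\delta_{x_1}(1,g_1\cdots g_nb)=\|q_1\|>0$, and the image is nontrivial. If $n=0$, the element lies in $\mathcal G_0$, which embeds. ∎

**Theorem 5.2.** *If $G$ has an arithmetical hierarchy, then $G\prec G^*$, and the theory of $G$ with constants is decidable.*

*Proof:* Assume that $\mathcal B_i\prec G^*$, which is trivial for $i=m$. We first prove that $\mathcal G(Q)\prec G^*$ for every convex $Q$ at every scale. The proof is by induction on formulas, for all $Q$ simultaneously. Only the existential step needs an argument.

Suppose that $\phi(x,y)$ has the same truth values in every $\mathcal G(Q)$ as in $G^*$. Let $G^*\models\exists y\,\phi(p,y)$, with $p$ in $\mathcal G(Q)$. Since $\mathcal B_i\prec G^*$, there is such a $y$ in $\mathcal B_i$.

Write $p=V(a)$ and $y=W(h)$. Here $V$ and $W$ are words with coefficients in $\mathcal B_{i-1}$, the tuple $a$ is in $Q_H$, and the tuple $h$ is in $H^*$. Define
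$$\Phi(a',h')\iff a',h'\text{ lie in }H^*\text{ and }G^*\models\phi\big(V(a'),W(h')\big).$$
This relation is internal. It is invariant, by lemma 5.1 and the inductive hypothesis. By theorem 4.3, $a$ has a witness $h'$ in $Q$. Then $W(h')\in\mathcal G(Q)$ satisfies $\phi(p,y)$ in $G^*$, and hence in $\mathcal G(Q)$. This completes the induction on formulas.

Now let $p$ lie in $\mathcal B_{i-1}$, and repeat the argument with $a$ empty. The second assertion of theorem 4.3 gives a witness $h'$ of finite length, so $W(h')\in\mathcal B_{i-1}$. By the Tarski–Vaught test, $\mathcal B_{i-1}\prec G^*$.

After $m$ steps we get $G\prec G^*$, and proposition 1.5 applies. ∎

## §6. Hyperbolic, Right-Angled Artin and Mapping Class Groups

It remains to construct hierarchies. The groups below have solvable word problem. All the graphs and maps are defined by finite combinatorial data, so the hierarchies are arithmetical.

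**Theorem 6.1.** *The theory of every hyperbolic group $G$, with constants, is decidable. Moreover, for each formula $\phi(x,y)$ there is a constant $c$ such that, whenever $\phi(a,y)$ has a solution in $G$, it has one of word length at most $c(1+\max_i|a_i|)$.*

*Proof:* Use one level, with $H=N=\Gamma=G$, $\ Z=1$, and $X$ a Cayley graph. Definition 1.1(3) and (H5) hold because balls are finite, and the other conditions are immediate. Apply theorem 5.2.

If no constant $c$ existed, a saturated elementary extension of $\mathbb N$ would contain a tuple $a$ whose shortest solution has length $s$, with $(1+\max_i|a_i|)/s$ infinitesimal. But at the scale $s$ the subgroup $\mathcal O=\mathcal G(\mathcal O)$ is elementary and contains $a$. ∎

**Theorem 6.2.** *The theory of every right-angled Artin group, with constants, is decidable.*

*Proof:* For a set $\Lambda$ of standard generators, let $A(\Lambda)$ be the subgroup it generates. Let $\Lambda^\perp$ be the set of generators outside $\Lambda$ that commute with all of $\Lambda$.

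The levels are the groups $H=\Gamma=A(\Lambda)$, for $\Lambda\ne\emptyset$, listed by increasing size of $\Lambda$. Take $Z=1$, $\ N=A(\Lambda)\times A(\Lambda^\perp)$, and $\perp$ empty.

Let $X$ be the Cayley graph of $A(\Lambda)$ with respect to $\Lambda$ and all the subgroups $A(\Lambda')$ with $\Lambda'\subsetneq\Lambda$. It is quasi-isometric to the top-level space of the hierarchically hyperbolic structure given by all standard subgroups. So it is hyperbolic and the action is acylindrical [BHS, §8 and §14]. There is no torsion, so the action is controlled. Let $A(\Lambda^\perp)$ act trivially on $X$. Then (H1), (H2) and (H5) are immediate.

Let $\pi(g)$ be the maximal prefix of $g$ that lies in $A(\Lambda)$. This map is $N$-equivariant and 1-Lipschitz. Given $g$ and any set $\Lambda'$, write $g=hg_0h'$ with $h\in A(\Lambda)$, $\ h'\in A(\Lambda')$, and $g_0$ shortest in the double coset. By the normal form theorem,
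$$\pi(gA(\Lambda'))=hA(\Lambda''),$$
where $\Lambda''$ consists of the generators in $\Lambda\cap\Lambda'$ that commute with all the letters of $g_0$.

This set has diameter at most 1 unless $\Lambda''=\Lambda$, which requires $\Lambda\subseteq\Lambda'$. That proves (H4). For $\Lambda'=\Lambda\cup\Lambda^\perp$, the equality $\Lambda''=\Lambda$ forces $g_0=1$, that is, $g\in N$. That proves (H3). Apply theorem 5.2. ∎

Let $\Sigma$ be a connected compact orientable surface with finitely many punctures. Its mapping class group $\mathrm{Mod}(\Sigma)$ preserves orientation, fixes the boundary pointwise, and may permute the punctures.

**Theorem 6.3.** *The theory of every finite index subgroup $G$ of $\mathrm{Mod}(\Sigma)$, with constants, is decidable.*

*Proof:* Write $\xi=3(\text{genus})-3+(\text{number of punctures and boundary components})$. If $\xi(\Sigma)\le0$, then $G$ is virtually free or virtually abelian. The first case is theorem 6.1, and in the second $G$ is interpretable in $(\mathbb Z,+)$. So assume $\xi(\Sigma)\ge1$.

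Glue a one-holed torus to each boundary component. Then $G$ embeds in the mapping class group of the larger surface [FM]. Fix a marking $\mu$ of that surface.

A *domain* is an isotopy class of connected essential subsurfaces $V\subseteq\Sigma$ that are annuli or have $\xi(V)\ge1$. Annuli around the boundary components of $\Sigma$ are included. There are finitely many $G$-orbits of domains. Choose one domain from each orbit, and list the annuli first and the others by increasing $\xi$. The list ends with $\Sigma$.

For a domain $V$, let $H$ consist of the elements of $G$ supported in $V$, and let $N$ be the stabilizer of $V$ in $G$. Put $gN\perp g'N$ if $gV$ and $g'V$ are distinct and disjoint.

Let $X$ be the curve graph of $V$, which is hyperbolic [MM1]. For an annulus, use a countable $N$-invariant graph quasi-isometric to the annular complex. Choose $\pi(g)$, equivariantly under $N$, in the subsurface projection of $g\mu$ to $V$ [MM2].

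*The controlled action.* If $V$ is an annulus, take $\Gamma=H\cong\mathbb Z$ and $Z=1$. The group $N$ centralizes $H$, which gives (H1).

Otherwise, let $Z$ be the intersection of $H$ with the group of twists about $\partial V$. Parametrize the boundary circles of $V$. Consider the classes, relative to the boundary, of homeomorphisms of $V$ that respect the parametrizations and agree, up to boundary twists, with the restriction of an element of $N$.

Divide this group by the kernel of $\mathrm{Mod}(V)\to\mathrm{Mod}(\Sigma)$, and call the quotient $\Gamma$. That kernel is generated by the differences of twists about pairs of circles that bound a complementary annulus [FM], so it is normal. The group $H$ is normal of finite index in $\Gamma$, and (H1) holds by construction.

Let $V^\circ$ be $V$ with its boundary circles replaced by punctures. The group $\Gamma/Z$ maps with finite kernel onto a finite index subgroup of $\mathrm{Mod}(V^\circ)$. So it acts coboundedly and acylindrically on $X$ [Bo].

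For definition 1.1(3) we use the barycenters of Durham, Minsky and Sisto [DMS]. For each $k$ there is a map $\tau:\mathrm{Mod}(V^\circ)^k\to\mathrm{Mod}(V^\circ)$ that is invariant under permutations, equivariant up to bounded error in the word metric, and takes values in the hierarchical hull of its arguments. In particular, $\tau(g_1,\dots,g_k)x_0$ is uniformly close to a geodesic between two of the points $g_jx_0$.

Finite subgroups of $\mathrm{Mod}(V^\circ)$ have bounded order. Let such a subgroup $F$ move $x$ by at most $r$. Choose $g$ with $gx_0$ close to $x$, and let $t$ be the barycenter of $Fg$. Then $d(tx_0,x)$ is bounded in terms of $r$, and $t^{-1}Ft$ lies in a fixed ball of the word metric. Replacing $t$ by a nearby element of the finite index subgroup and lifting it to $\Gamma/Z$ gives definition 1.1(3).

*The remaining conditions.* Mapping classes with disjoint supports commute, which gives (H2). For (H3) and (H4) we use two standard facts [MM2]:

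- Two given multicurves or markings have uniformly bounded distance in all the domains to which both project.
- A mapping class supported in a domain disjoint from $V$ acts trivially on $X$ if $V$ is not an annulus. If $V$ is an annulus, the powers of the twist about a different, disjoint curve move the points of $X$ a uniformly bounded amount.

The first fact bounds the diameter of $\pi(gS)$. Now let $V'$ be $V$ or an earlier domain in the list, and suppose that $gV'\ne V$. By the ordering, $V$ is not contained in $gV'$. So either $gV'$ is disjoint from $V$, or $g\,\partial V'$ projects to $V$.

In the first case, the second fact bounds the diameter of $\pi(gH')$, where $H'$ is the level of $V'$. In the second case, for every $n$ that stabilizes $V'$, the projections of $gn\mu$ and of $g\,\partial V'=gn\,\partial V'$ are uniformly close, by the first fact. This proves (H3) and (H4).

Condition (H5) is clear for annuli. For other domains, $H$ has finitely many orbits of edges in $X$. So an element of length at most $r$ is a product of boundedly many elements taken from a fixed finite set and from the stabilizers of finitely many curves. Such a stabilizer has a finite index subgroup that is a product of commuting groups, each supported on an annulus or on a domain of smaller complexity. These groups are conjugate in $G$ to earlier levels. This proves (H5), and theorem 5.2 applies. ∎
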